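\documentclass[12pt, reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\pair}[1]{\left\langle #1 \right\rangle}
\newcommand{\para}[1]{\medskip\noindent\textbf{#1.}}
\DeclareMathOperator{\Pic}{Pic}
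\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}

\title[The Severi problem for toric surfaces]{Logarithmic winding numbers and the Severi problem for toric surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The integral curves of a given geometric genus in an ample linear system on a complex toric surface form a Severi variety. We show that it is irreducible whenever the surface is smooth. For sufficiently ample systems on singular toric surfaces, we show that its components are classified by the periods of the logarithmic derivative $df/f$ of the normalization map, as predicted by Lang and Tyomkin. Both results rest on a degeneration theorem that holds for every lattice polygon.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Delta$ be a convex lattice polygon with $r$ lattice points on its boundary and $\delta$ in its interior, and let $(X,L)$ be the associated polarized complex toric surface, with dense torus $T$. For $0 \le g \le \delta$, the {\em Severi variety} $V_g(\Delta) \subset |L|$ is the space of integral curves of geometric genus $g$ that meet the toric boundary transversely. The {\em Severi problem} asks for its irreducible components. Our main result solves this problem for all smooth toric surfaces.

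\begin{maintheorem}\label{theorem:smooth}
Let $X$ be a smooth projective toric surface over $\C$, and let $L$ be any ample line bundle on $X$, with polygon $\Delta$. Then $V_g(\Delta)$ is irreducible for all $0 \le g \le \delta$.
\end{maintheorem}

When $X$ is singular, winding numbers give an obstruction to irreducibility. Let $f: C^\circ \to T$ be the normalization of the part of a curve lying in $T$. Integrating $df/f$ assigns to every loop in $C^\circ$ a vector in $N = H_1(T;\Z)$. These vectors form the {\em winding lattice} of the curve. It contains the lattice $N_\Delta$ spanned by the primitive normals to the sides of $\Delta$. We find that for sufficiently ample $L$ it is a complete invariant.

\begin{maintheorem}\label{theorem:lattice}
Suppose that every side of $\Delta$ has lattice length at least $5$, and let $1 \le g \le \delta$. Two curves lie in the same irreducible component of $V_g(\Delta)$ if and only if they have the same winding lattice. The number of components is the number of positive divisors $d$ of $[N:N_\Delta]$ for which
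\[
g \le \frac{\Area(\Delta)}{d} - \frac{r}{2} + 1.
\]
\end{maintheorem}

The principal step toward both theorems needs no hypothesis on the polygon.

\begin{maintheorem}\label{theorem:degeneration}
For every $\Delta$ and every $g \ge 1$, the closure of each irreducible component of $V_g(\Delta)$ contains an irreducible component of $V_{g-1}(\Delta)$. In particular, it contains the irreducible variety $V_0(\Delta)$.
\end{maintheorem}

\begin{remark}
The bound $5$ in Theorem \ref{theorem:lattice} has not been optimized. Some hypothesis is needed, since Lang--Tyomkin \cite{LT} found further invariants for certain polygons of width two, which they call kites. Proposition \ref{prop:nonthin} treats many singular surfaces whose polygons have short sides, but we do not classify the components for all of them.
\end{remark}

\para{Context: the Severi problem} Irreducibility for $\CP^2$ was asserted by Severi and proved by Harris \cite{Harris}. The plan of degenerating to a rational curve and then permuting its nodes goes back to them. Tyomkin \cite{TyHirz} treated Hirzebruch surfaces. Christ--He--Tyomkin gave a tropical proof for the plane in all characteristics \cite{CHT1}. They proved Theorem \ref{theorem:degeneration} for {\em $h$-transverse} polygons \cite{CHT2}, and irreducibility for a large class of these \cite{CHT3}. Here $\Delta$ is $h$-transverse if some nonzero integral linear function takes only the values $0, \pm 1$ on its primitive normals. This is a strong restriction: every smooth toric surface has a toric blowup that violates it. To our knowledge, for general smooth toric surfaces the problem had been settled only in genus zero and, by Barash--Tyomkin \cite{BT}, in genus one.

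Reducible examples on singular surfaces are due to Tyomkin \cite{TyEx} and Lang--Tyomkin \cite{LT}. The latter paper introduces the lattice invariant, shows that the count in Theorem \ref{theorem:lattice} is a lower bound, and predicts that it is sharp for sufficiently ample systems. For such systems, Lang \cite{Lang} computed the monodromy on the nodes of a rational curve.

\para{Context: winding numbers and monodromy} Winding numbers also appear in Salter's work \cite{Salter} on polynomials with critical points of prescribed multiplicities. There, $df/f$ defines a winding number on arcs, and this turns out to be the only constraint on the braid monodromy. The proof singles out the {\em admissible} arcs, those of winding number zero, and propagates explicit local deformations through a connected graph. We borrow the term ``admissible'' for maps into a two-dimensional torus. Our winding numbers measure the turning of $f$, where those of \cite{Salter} measure the turning of a tangent vector.

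\para{Approach} A nonseparating loop on a curve can be pinched to a node inside $T$ only if it is admissible. To prove Theorem \ref{theorem:degeneration} we must therefore produce an admissible vanishing cycle. Following \cite{CHT1,CHT2}, we degenerate a one-parameter family of curves to a family of tropical curves parametrized by a graph. From those papers we also take the balancing of edge lengths, and the idea of opening a contracted loop at a cusp of a modular curve and following it to infinity.

Two new steps replace the floor decompositions on which those papers rely. First, positivity of the Hodge bundle forces an elliptic component of varying modulus to appear somewhere in the family. Second, if this component carries no admissible vanishing cycle, it can be moved across any adjacent edge of the tropical curve. We move it toward an unbounded edge, where an admissible vanishing cycle must exist.

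For the second half of the argument, we show that rational curves with an admissible node realize every braid of their $r$ boundary points. It follows that the admissible nodes can be permuted arbitrarily.

\para{Outline} Section \ref{section:winding} collects basic facts on Severi varieties and winding numbers. Section \ref{section:tropical} proves a general position statement for tropical curves. Section \ref{section:vanishing} finds admissible vanishing cycles and proves Theorem \ref{theorem:degeneration}. Section \ref{section:nodes} studies the monodromy of nodes, and Section \ref{section:proofs} proves Theorems \ref{theorem:smooth} and \ref{theorem:lattice}.

\section{Severi varieties and winding numbers}\label{section:winding}

Here we fix notation, recall the classical deformation theory in a form adapted to $df/f$, and define the winding invariants.

\subsection{Basic setting}
Let $M \cong \Z^2$ be the character lattice of $T$, with dual $N$, so that $\Delta \subset M_\R$. Write $\chi^m$ for the character given by $m \in M$. Divide $\partial \Delta$ into primitive vectors $m_1, \dots, m_r$, running counterclockwise, and let $n_1, \dots, n_r \in N$ be their primitive inward normals. Then $\sum n_i = 0$. We orient $N$ so that $\det(\,\cdot\,, n_i) = \pair{m_i, \cdot\,}$.

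Let $P \subset |L|$ be the open set of Laurent polynomials $F$, up to scale, whose Newton polygon is $\Delta$ and whose restriction to each side has distinct roots. It has dimension $r + \delta - 1$. The curve $F=0$ has arithmetic genus $\delta$ and meets the boundary transversely at points $p_1, \dots, p_r$, with $\ord_{p_i} \chi^m = \pair{m, n_i}$. We take $V_g = V_g(\Delta)$ to be a subset of $P$, and take closures in $P$.

The {\em boundary values} $c_i = \chi^{m_i}(p_i)$ determine the boundary coefficients of $F$ up to scale. By Vieta's formula, they satisfy $\prod c_i = (-1)^r$. The same formula applies to a factor of $F$. Hence $F$ is irreducible as soon as no proper nonempty subset of the $c_i$ has product $\pm 1$.

Every member of $V_0$ is, up to translation in $T$, the image of a map
\begin{equation}\label{eq:rational}
f_p(z) = \prod_{i=1}^r (z - p_i)^{n_i}, \qquad p \in \cM_{0,r}.
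\end{equation}
The general such image lies in $V_0$, so $V_0$ is irreducible.

\subsection{Deformations}
Consider a family of distinct integral curves of genus $g$. Near a general point of the base, the normalization maps $f: C \to X$ vary holomorphically. A tangent vector $\xi$ to the base determines a $1$-form
\[
\sigma_\xi = \det\left(\frac{df}{f}, \frac{\partial_\xi f}{f}\right)
\]
on $C$. It has at most simple poles, located at the points over the boundary, and its residue at $p_i$ is $\pm \partial_\xi \log c_i$. It vanishes identically only if $\partial_\xi F$ vanishes on the curve. Thus $\xi \mapsto \sigma_\xi$ is injective at a general point of the base.

\begin{lemma}\label{lemma:dimension}
Every irreducible component of $V_g$ has dimension $r + g - 1$ and dominates the space of boundary values.
\end{lemma}
\begin{proof}
In the versal deformation of a plane curve singularity, the equigeneric locus has codimension equal to the delta invariant \cite{DH}. So each component has dimension at least $r+g-1$. This is the dimension of $H^0(C, K_C(\sum p_i))$, and so $\xi \mapsto \sigma_\xi$ is an isomorphism at a general point. The residues of these forms are arbitrary subject to having sum zero.
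\end{proof}

\begin{remark}
The same count shows that transversality to the boundary holds generically on every component of the space of integral genus $g$ curves in $|L|$ that avoid the singular points of $X$. Imposing it therefore loses no components.
\end{remark}

Now let $F \in V_h$ be nodal, with normalization $C$. If $G$ is supported in $\Delta$ and vanishes at the nodes, then the Poincar\'e residue of $\frac{G}{F} \frac{dx \wedge dy}{xy}$ lies in $H^0(C, K_C(\sum p_i))$, and it determines $G$ modulo $F$. Comparing dimensions, the nodes impose independent conditions on $|L|$, and so they can be smoothed independently. This gives the following classical description.

\begin{lemma}\label{lemma:branches}
Near a nodal curve in $V_h$, the closure of $V_g$ for $g \ge h$ is a union of smooth branches, one for each choice of $g-h$ nodes to be smoothed. Each branch contains the branches obtained by smoothing a subset of its chosen nodes. \qed
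\end{lemma}

\subsection{Winding numbers}

\begin{definition}[Winding vector, winding lattice]
Let $f: C^\circ \to T$ be the normalization of a member of $V_g$, with the points $p_i$ removed. If $\gamma$ is a path in $C^\circ$ whose image under $f$ is closed, its {\em winding vector} is
\[
\psi(\gamma) = \frac{1}{2 \pi i}\int_\gamma \frac{df}{f} \in N.
\]
The {\em winding lattice} is $N_C = \psi(H_1(C^\circ;\Z))$.
\end{definition}

A small loop about $p_i$ has winding vector $n_i$, so $N_\Delta \subset N_C$. Since $n_1$ is primitive, $N/N_\Delta$ is a finite cyclic group. An equigeneric family over a normal base can be normalized simultaneously \cite{Teissier}, so $N_C$ is constant on each irreducible component of $V_g$. Smoothing a node enlarges $N_C$ by the winding vector of an arc joining the two preimages of that node.

\begin{definition}[Winding class, admissible node]
Consider a node of a rational curve, with an ordering of its branches. Its {\em winding class} is $\psi(\gamma) \in N/N_\Delta$, where $\gamma$ is any arc from its first preimage to its second. The node is {\em admissible} if this class is zero.
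\end{definition}

\section{Constrained tropical curves}\label{section:tropical}

The objective of this section is Lemma \ref{lemma:simple}. It is a variant of Mikhalkin's general position theorem \cite{Mikhalkin}, and we include a proof.

\begin{definition}[Tropical curve, admissible edge]
A {\em tropical curve} is a finite connected metric graph $\Gamma$ with $r$ labeled unbounded edges ({\em legs}), together with a continuous map $h: \Gamma \to N_\R$ subject to three conditions:
\begin{itemize}
\item $h$ is affine on each oriented edge $e$, with {\em slope} $u_e \in N$;
\item the outward slope of the $i^{th}$ leg is $n_i$;
\item the outgoing slopes at each vertex sum to zero.
\end{itemize}
We write $b(\Gamma)$ for the first Betti number. An edge is {\em contracted} if $u_e = 0$, and {\em admissible} if it is contracted and nonseparating.
\end{definition}

The third condition has two standard consequences. First, $|\pair{m,u_e}| \le \sum_i |\pair{m,n_i}|$ for all $m$, so only finitely many slopes occur. Second, there is a {\em maximum principle}: if $A$ is a connected set of vertices and $\pair{m,u_e} = 0$ for all edges leaving $A$, then $\pair{m,h}$ is constant on $A$.

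The {\em core} of $\Gamma$ is obtained by repeatedly deleting $1$-valent vertices together with their edges (which are contracted), and then erasing $2$-valent vertices. It has the same image and Betti number as $\Gamma$.

A {\em flow} on $\Gamma$ is an antisymmetric real function on the oriented edges and legs whose outgoing values at each vertex sum to zero. The flows form a vector space of dimension $r - 1 + b(\Gamma)$. The {\em moment} of an edge $e$ is $\det(h(x), u_e)$, for any $x \in e$. The moments form a flow.

\begin{definition}[Constrained, simple]
Fix $g \ge 1$, integers $\mu_1, \dots, \mu_r$ with sum zero, and points $\eta_1, \dots, \eta_{g-1} \in N$. A tropical curve is {\em constrained} if $b(\Gamma) \le g$, the $i^{th}$ leg has moment $\mu_i$, and $h(\Gamma)$ contains every $\eta_j$.

A tropical curve is {\em simple} if every vertex $v$ is trivalent, the slopes at $v$ span $N_\R$, and the only edges whose images contain $h(v)$ are the three edges at $v$.
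\end{definition}

A simple curve has no contracted edges, and $h$ identifies only finitely many pairs of its points, none of which is a vertex.

\begin{lemma}\label{lemma:simple}
Suppose that $(\mu, \eta)$ avoids a certain finite union of proper linear subspaces. Then every constrained curve has $b(\Gamma) \ge g-1$. Moreover, the constrained curves with $b(\Gamma) = g-1$ have only finitely many cores, and these cores are simple.
\end{lemma}
\begin{proof}
We may assume that $\Gamma$ is its own core. For $x \in N_\R$, let $E_x$ be the set of edges whose images contain $x$. Let $W$ be the space of flows $\varphi$ with the following property: for every $x$ there is $x' \in N_\R$ such that $\varphi(e) = \det(x', u_e)$ for all $e \in E_x$. The moment flow lies in $W$.

Choose a non-contracted edge $e_j \in E_{\eta_j}$ for each $j$. Evaluation on the legs and on the $e_j$ is a linear map $W \to \R^{r-1} \times \R^{g-1}$, whose image contains $(\mu, (\det(\eta_j, u_{e_j}))_j)$. There are finitely many possibilities for the graph, the slopes, the collection of sets $E_x$, and the $e_j$. Each possibility for which evaluation is not surjective confines $(\mu,\eta)$ to a proper subspace. We exclude these subspaces. Then
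\[
r + g - 2 \le \dim W \le r - 1 + b(\Gamma),
\]
which proves the first claim.

Suppose that $b(\Gamma) = g-1$, so that {\em every} flow lies in $W$. Let $\Gamma^+$ be the graph obtained by joining the legs at one new vertex; flows are cycles on $\Gamma^+$. We claim that $\Gamma^+$ is $3$-edge-connected.

All flows vanish on a contracted edge, so such an edge is a bridge of $\Gamma^+$. Conversely, a bridge cuts off a connected set $A$ of vertices of $\Gamma$. The bridge is contracted, and by the maximum principle so is every edge within $A$. Then all these edges are bridges and $A$ spans a tree. This is impossible, as all valences are at least $3$. So there are no bridges and no contracted edges.

Next suppose that exactly two edges leave a connected set $A$ of vertices of $\Gamma$. Their slopes are opposite, and by the maximum principle all edges meeting $A$ are parallel. A flow in $W$ that vanishes on one edge at a vertex of $A$ thus vanishes on all edges at that vertex. But $A$ contains a cycle, again by the valence condition, and the flow around this cycle vanishes on the two edges leaving $A$. This contradiction proves the claim.

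Let $v$ be a vertex and $x = h(v)$. Suppose that deleting $E_x$ from $\Gamma^+$ leaves $k$ components. The restrictions of flows to $E_x$ form a space of dimension $|E_x| - k + 1$. By the definition of $W$, this is at most the dimension of the span of the slopes in $E_x$, and so at most $2$. As $|E_x| \ge 3$, we have $k \ge 2$, and then $|E_x| \ge 3k/2$ by $3$-edge-connectivity. These inequalities force $k = 2$ and $|E_x| = 3$, with the slopes spanning $N_\R$. Hence $\Gamma$ is simple.

Finally, evaluation is now bijective, so the discrete data determine the moments. These in turn determine the positions of the vertices, which proves finiteness.
\end{proof}

We fix such a choice of $(\mu,\eta)$. Any positive integer multiple of it serves equally well.

\section{Admissible vanishing cycles}\label{section:vanishing}

In this section we prove Theorem \ref{theorem:degeneration}. Let $V$ be an irreducible component of $V_g$ with $g \ge 1$, and let $\partial V$ be the set of integral curves of genus less than $g$ in its closure. By Lemma \ref{lemma:dimension}, it suffices to show that $\dim \partial V \ge r + g - 2$. We suppose throughout the section that $\dim \partial V < r+g-2$, and seek a contradiction.

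\subsection{A family of tropical curves}

\begin{construction}[The surface $\cZ$]\label{construction:Z}
A {\em condition} consists of boundary values $c_1, \dots, c_r$ and points $Q_1, \dots, Q_{g-1} \in T$ through which a curve is required to pass. By Lemma \ref{lemma:dimension} and our supposition, a general condition has three properties:
\begin{itemize}
\item every curve in $P$ satisfying it is integral;
\item the members of $V$ satisfying it form a nonempty curve;
\item no member of $\partial V$ satisfies it.
\end{itemize}
Choose one such condition. Then $(c_i t^{\mu_i}, Q_j t^{\eta_j})$ is also general for all but finitely many $t \in \C^*$.

The members of $V$ satisfying these conditions sweep out a surface over the $t$-line. We pass to a finite cover of a component dominating the line, and apply stable and semistable reduction near $t = 0$. The base change involved replaces $(\mu,\eta)$ by a multiple. We obtain the following data.
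\begin{enumerate}
\item A smooth surface $\cZ$, proper over a disk with coordinate $t$. Its fibers are connected and are smooth for $t \ne 0$. Its central fiber is reduced with simple normal crossings.
\item Finitely many disjoint sections $H$ of $\cZ$. We write $\cZ^\circ$ for the complement of these and of the central fiber.
\item A family $\cC \to \cZ$ of stable $r$-pointed curves of genus $g$.
\item A map $F: \cZ^\circ \to V$, meromorphic on $\cZ$ and nonconstant on the fibers. The curve $F(o)$ satisfies the condition with parameter $t(o)$, and its normalization is $\cC_o$.
\end{enumerate}
We scale $F$ so that one vertex coefficient is $1$. The boundary coefficients then depend only on $t$.
\end{construction}

Consider a holomorphic arc through a point $o \in \cZ$ that otherwise lies in $\cZ^\circ$. It determines a tropical curve in the standard way \cite{TyTrop}. The graph is the dual graph of $\cC_o$, and the length of an edge is the order of vanishing of the smoothing parameter of the node. For a vertex $v$, the number $\pair{m,h(v)}$ is the order of $\chi^m$ along the component $C_v$. We will use the following properties.
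\begin{enumerate}
\item[(T1)] The slope $u_e$ is the winding vector of the vanishing cycle of $e$. In particular, it does not depend on the arc.
\item[(T2)] The leading term of $\chi^m$ along $C_v$ is a rational function on the normalization of $C_v$, with divisor $\sum \pair{m,u_e} s_e$. The sum is over the edges and legs leaving $v$, and $s_e$ is the corresponding special point. If $\pair{m,u_e} = 0$, then the leading terms agree at the two branches of the node $e$.
\item[(T3)] Writing $F = \sum a_m \chi^m$, the image $h(\Gamma)$ is the corner locus of $\min_m (\ord a_m + \pair{m, \cdot\,})$. This is Kapranov's theorem.
\end{enumerate}

Let $\Lambda$ be the dual graph of the central fiber of $\cZ$, with edges of length one and with a ray attached for each section $H$. Let $o$ be a point of a component $Y$ of the central fiber. Choose coordinates near $o$ in which $Y = \{w = 0\}$ and $\cZ \setminus \cZ^\circ \subset \{ww' = 0\}$. Since $\cC$ is smooth over $\cZ^\circ$, the smoothing parameter of each node of $\cC_o$ is a unit times a monomial $w^k w'^{k'}$.

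Divide lengths and positions by the order of $t$ along the arc. We then obtain a constrained tropical curve $\Gamma_\lambda$ for each rational point $\lambda \in \Lambda$. At distance $s$ from the vertex $Y$, the node above has length $(1-s)k + sk'$ on a bounded edge of $\Lambda$, and $k + sk'$ on a ray. Thus along an open edge of $\Lambda$, the graph and the slopes are constant, while lengths and positions are affine. At an endpoint, the edges whose length has become zero are collapsed.

The graph $\Gamma_Y$ is the dual graph of the general fiber over $Y$. The monomial form of the smoothing parameters shows that a fiber over $Y$ can have additional nodes only where $Y$ meets another component or a section. So every such fiber determines an edge of $\Lambda$ at $Y$.

\begin{lemma}[Balancing]\label{lemma:balance}
Let $e$ be a bounded edge of $\Gamma_Y$ that is preserved by all automorphisms of this tropical curve. Suppose that the normalized components through the node $e$, with their special points, have constant moduli along $Y$. Then the outgoing derivatives of the length of $e$, along the edges of $\Lambda$ at $Y$, sum to zero.
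\end{lemma}
\begin{proof}
By the first hypothesis, the node $e$ defines a section of $\cC$ over $Y$. In a neighborhood of $Y$, its smoothing parameter defines a divisor $D$. The central fiber is reduced and has intersection number zero with $Y$, so the sum in question is $D \cdot Y$. On the other hand, $\mathcal{O}(D)|_Y$ is the tensor product of the tangent lines to the two branches at the node \cite[Chapter XIII]{ACG}. By the second hypothesis, this bundle has degree zero.
\end{proof}

\begin{lemma}\label{lemma:pole}
Some coefficient of $F$ has a pole along one of the sections. For every section $H$ along which a coefficient has a pole, the general fiber of $\cC$ over $H$ has a nonseparating node with nonzero winding vector.
\end{lemma}
\begin{proof}
The first claim holds because $F$ is nonconstant on the compact fibers of $\cZ$.

For the second, take an arc through a general point of $H$, inside a fiber of $t$. The boundary values are constant along this arc, so all legs of its tropical curve have moment zero. The vertex coefficients of $F$ have order zero, while some other coefficient has negative order. The region where a given vertex of $\Delta$ attains the minimum in (T3) is therefore a two-dimensional convex polyhedron that does not contain $0$. One of its sides lies on a line missing $0$, so some edge has nonzero moment, and hence nonzero slope. A flow that vanishes on the legs vanishes on all separating edges, so this edge is nonseparating.
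\end{proof}

\subsection{Elliptic components}

\begin{definition}[Active vertex]
A vertex $Y$ of $\Lambda$ is {\em active} if the general fiber over $Y$ has a component of geometric genus one whose $j$-invariant is nonconstant along $Y$.
\end{definition}

\begin{lemma}\label{lemma:active}
There is an active vertex.
\end{lemma}
\begin{proof}
By Lemma \ref{lemma:pole}, the Jacobians over a general fiber of $\cZ$ degenerate, so they are not all isomorphic. The determinant of the Hodge bundle is pulled back from an ample class on the Satake compactification. Hence it has positive degree on this fiber, and so on some component $Y$ of the central fiber.

After a finite base change, the degree on $Y$ is the sum of the Hodge degrees of the normalized components of the fibers. By Lemma \ref{lemma:simple}, $b(\Gamma_Y) \ge g-1$, so the genera of these components sum to at most one. Thus there is an elliptic component of positive Hodge degree, and its $j$-invariant is nonconstant.
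\end{proof}

Let $Y$ be active, with elliptic component $C_v$. Then $b(\Gamma_Y) = g-1$, and the core $\Gamma_0$ of $\Gamma_Y$ is simple. All vertices other than $v$ have valence at least $3$ by stability. So there are three possibilities: $v$ is $1$-valent; $v$ is an interior point of an edge or leg of $\Gamma_0$; or $\Gamma_Y = \Gamma_0$ and $v$ is trivalent.

\begin{definition}[Doubled segment]
Let $e = [v,v']$ be a bounded edge of a simple constrained curve $\Gamma_0$ with $b(\Gamma_0) = g-1$, and let $v \le x < y \le v'$ be points of $e$. We say that $\Gamma_\lambda$ has {\em type $[x,y]$} if it is obtained from $\Gamma_0$ by replacing the segment $[x,y]$ with two edges whose slopes are positive multiples of $u_e$. In this case $b(\Gamma_\lambda) = g$, so all components are rational.
\end{definition}

\begin{lemma}\label{lemma:cusp}
Suppose that no $\Gamma_\lambda$ has an admissible edge, and let $Y$, $v$ and $\Gamma_0$ be as above. Then $v$ is a vertex of $\Gamma_0$, and every edge $e$ at $v$ is bounded. Writing $e = [v,v']$, there is an edge of $\Lambda$ at $Y$ along which $\Gamma_\lambda$ has type $[v,y]$ with $y \ne v'$.
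\end{lemma}
\begin{proof}
Let $s_1, \dots, s_k$ be the special points of $C_v$, so $k \le 3$. If $k = 3$, number them so that $s_3$ corresponds to $e$. By (T2) and simplicity, their differences are torsion points. Since $j$ is nonconstant, a finite cover of $Y$ maps onto the closure in $\overline{\cM}_{1,k}$ of a family
\[
\bigl(\C/(\Z + \tau\Z);\ s_i = a_i + b_i \tau\bigr), \qquad \operatorname{Im} \tau > 0,
\]
with $a_i, b_i \in \Q$ fixed and $s_1 = 0$. If $k \ge 2$, a change of basis in $\SL_2(\Z)$ arranges that $b_2 = 0$. Now let $\operatorname{Im} \tau \to \infty$. The limit occurs at some point of $Y$, and so determines an edge of $\Lambda$.

If $k \le 2$ or $b_3 \in \Z$, the limit is an irreducible nodal curve. Its node is a loop of $\Gamma_\lambda$, hence an admissible edge, contrary to hypothesis.

So $k = 3$, and the limit consists of two rational curves meeting twice, one carrying $s_1, s_2$ and the other carrying $s_3$. The two new edges have lengths $\ell', \ell'' > 0$ and slopes $u', u''$ satisfying
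\[
\ell' u' = \ell'' u'', \qquad u' + u'' = u_e.
\]
Thus $u'$ and $u''$ are positive multiples of $u_e$. In particular $u_e$ is not primitive, so $e$ is not a leg. Merging the two new edges gives a constrained curve with Betti number $g-1$, which depends continuously on $\lambda$. By the finiteness in Lemma \ref{lemma:simple}, it is always $\Gamma_0$.
\end{proof}

The next lemma is the basic move: it transports the elliptic component across an edge.

\begin{lemma}\label{lemma:transport}
In the situation of Lemma \ref{lemma:cusp}, there is an active vertex $Y'$ with $\Gamma_{Y'} = \Gamma_0$ whose elliptic component lies at $v'$.
\end{lemma}
\begin{proof}
We first study a fiber of type $[x,y]$. Choose $m \ne 0$ with $\pair{m,u_e} = 0$. If $x = v$, then $C_x$ has four special points. Take a coordinate $z$ on $C_x$ in which the other two edges of $\Gamma_0$ at $v$ lie at $0$ and $\infty$. Let $\alpha \ne 0,1$ be the ratio of the coordinates of the two nodes of the doubled segment. By (T2) and simplicity, the leading term of $\chi^m$ is a multiple of $z^d$ for a fixed $d \ne 0$. So the ratio of its values at these two nodes is $\alpha^d$. If $x \ne v$, the leading term is constant on $C_x$, and we set $\alpha = 1$. Define $\alpha'$ and $d'$ in the same way at $y$ and $v'$. By (T2),
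\begin{equation}\label{eq:ratio}
\alpha^d = (\alpha')^{d'}.
\end{equation}

Consider a vertex of $\Lambda$ of type $[x,y] \ne [v,v']$. By \eqref{eq:ratio}, both $\alpha$ and $\alpha'$ are roots of unity, so the stable curve is constant along this component. Hence the graph is the same along every edge of $\Lambda$ at this vertex. Moreover, Lemma \ref{lemma:balance} applies to the edges $[v,x]$ and $[y,v']$, whenever they are present. As in Lemma \ref{lemma:cusp}, the curve $\Gamma_0$ does not change as we move. In particular, $x$ and $y$ can vary only along bounded edges of $\Lambda$.

{\em Step 1: moving $y$ to $v'$.} Leave $Y$ along the edge given by Lemma \ref{lemma:cusp}. The length of $[y,v']$ decreases. If it is still positive at the next vertex, then by balancing we can continue along an edge on which it decreases further. Since $\Lambda$ is finite, we reach a vertex $Y_1$ of type $[v,v']$.

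{\em Step 2: detaching $x$ from $v$.} After ordering the two nodes, which may require a double cover, $\alpha$ and $\alpha'$ are rational functions on $Y_1$. The function $\alpha'$ is not identically $1$, but it takes the value $1$ at the point through which we arrived. So it is nonconstant, and by \eqref{eq:ratio} so is $\alpha$.

Choose a point where $\alpha = 1$. There the two nodes on $C_v$ collide and bubble off. At the same point $\alpha'$ is a root of unity, so $C_{v'}$ either stays smooth or degenerates in the same way. The corresponding edge of $\Lambda$ has type $[x,y]$ with $x \ne v$, and the length of $[v,x]$ increases along it.

{\em Step 3: moving $x$ to $y$.} As long as $x < y$ at the next vertex, balancing lets us continue with the length of $[v,x]$ increasing. So we reach a vertex $Y'$ at which $x = y \ne v$. The doubled segment has collapsed, and the general fiber over $Y'$ has an elliptic component at $x$. Its $j$-invariant has a pole at the point through which we arrived, so $Y'$ is active. By Lemma \ref{lemma:cusp}, $x$ is a vertex of $\Gamma_0$, and hence $x = v'$.
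\end{proof}

\begin{proposition}\label{prop:admissible}
Some $\Gamma_\lambda$ has an admissible edge.
\end{proposition}
\begin{proof}
Suppose not, and start from the active vertex given by Lemma \ref{lemma:active}. Since $\Gamma_0$ is connected, Lemma \ref{lemma:transport} moves the elliptic component to a vertex adjacent to a leg. This contradicts Lemma \ref{lemma:cusp}.
\end{proof}

\subsection{Proof of Theorem \ref{theorem:degeneration}}
It remains to stretch an admissible edge to infinite length.

Suppose that $\Gamma_\lambda$ has an admissible edge $e$. Then $\Gamma_\lambda \setminus e$ is constrained. By Lemma \ref{lemma:simple}, $b(\Gamma_\lambda) = g$, all components are rational, and the core $\Gamma_0$ of $\Gamma_\lambda \setminus e$ is simple. Since all valences in $\Gamma_\lambda$ are at least $3$, one of the following holds:
\begin{enumerate}
\item $e$ joins two distinct points of $\Gamma_0$ with the same image;
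\item $e$ is a loop, joined to $\Gamma_0$ by a contracted separating edge;
\item $e$ is a loop based at an interior point of an edge or leg of $\Gamma_0$;
\item $e$ is a loop based at a vertex of $\Gamma_0$.
\end{enumerate}
In each case $e$ is the only admissible edge.

We claim that Lemma \ref{lemma:balance} applies to $e$ when $\lambda$ is a vertex. In cases (1) and (2), the components through $e$ have three special points. In case (3), put the two other special points at $0$ and $\infty$. By (T2), the ratio of the coordinates of the two branches of $e$ is a root of unity. In case (4), the two branches have the same image under the map from the thrice-punctured sphere to $T$ given by the leading terms. Up to translation, this map is determined by the slopes. It is birational onto its image, since the induced cover of the normalized image is totally ramified at three points. So it identifies only finitely many pairs of points. In all cases the moduli are constant, as claimed.

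Let $\ell(\lambda)$ be the length of the admissible edge of $\Gamma_\lambda$, or zero if there is none. This function is continuous and is affine on each edge of $\Lambda$. It vanishes at an active vertex, and it is positive somewhere by Proposition \ref{prop:admissible}. Since $\Lambda$ is connected, $\ell$ increases along some edge. By balancing, we can continue along edges on which it increases until we enter a ray. Let $H$ be the corresponding section. The general fiber of $\cC$ over $H$ then has a nonseparating node.

Along this ray, a nonseparating edge other than $e$ lies in a bounded edge of $\Gamma_0$, or else, in case (1), between the base of a leg and a double point of $\Gamma_0$. There are finitely many $\Gamma_0$, so these edges have bounded length. Hence no nonseparating node with nonzero winding vector persists over $H$. By Lemma \ref{lemma:pole}, $F$ has no pole along $H$.

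At a general point of $H$, therefore, $F$ defines a curve in the closure of $V$ that satisfies a general condition. This curve is integral. Its normalization is dominated by a component of a semistable limit, and all such components have genus less than $g$ because there is a nonseparating node. So the curve lies in $\partial V$, contradicting Construction \ref{construction:Z}. \qed

\section{Monodromy of admissible nodes}\label{section:nodes}

We now turn to rational curves. Let $U \subset \cM_{0,r}$ be the open set on which the map $f_p$ of \eqref{eq:rational} is birational onto a nodal curve in $V_0$. The group $\pi_1(U)$ permutes the $\delta$ nodes. The objective of this section is Proposition \ref{prop:monodromy}, which holds outside the following narrow class of polygons.

\begin{definition}[Thin polygon]
We say that $\Delta$ is {\em thin} if there is a nonzero $m \in M$ such that the sequence $\pair{m,n_1}, \dots, \pair{m,n_r}$ has either at most three nonzero terms, or exactly four, of the form $a, -a, b, -b$ in some order.
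\end{definition}

Taking $m = m_1$ shows that a polygon with $r \le 4$ is thin. The same choice shows that twice a triangle with three boundary points is thin.

\subsection{Local monodromy}
The next lemma follows the classical analysis of \cite{DH2}.

\begin{lemma}\label{lemma:meridian}
If $r \ge 4$, then $U$ is nonempty. If $\Delta$ is not thin, then $f_p$ is birational onto its image outside codimension two, and a meridian of any divisor in $\cM_{0,r} \setminus U$ acts on the nodes trivially or by a transposition.
\end{lemma}
\begin{proof}
Suppose that $f_p$ has degree $d \ge 2$ onto its image. Since the $n_i$ are primitive, the normalized image has $r/d \ge 3$ boundary points. Such maps depend on at most $(r/d - 3) + (2d-2)$ parameters, so they have codimension at least $(d-1)(r/d-2)$. This is positive, and it equals $1$ only if $\Delta$ is twice a triangle with three boundary points.

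Now let $p$ be a general point of an irreducible subvariety of codimension $\epsilon \le 1$, and suppose that $f = f_p$ is birational. Including translations, the forms $\sigma_\xi$ span a subspace of codimension $\epsilon$ in $\Omega = H^0(K_{\CP^1}(\sum p_i))$. The singularities persist along the subvariety, and they impose linear conditions on the $\sigma_\xi$ as follows. We use logarithmic coordinates on $T$, and write $\nu$ for the velocity of the singular point in the direction $\xi$.
\begin{enumerate}
\item At a branch of multiplicity $k$, the form $\sigma_\xi$ vanishes to order $k-1$.
\item Suppose that two smooth branches have contact of order $k$, and write them as graphs of functions $g_1, g_2$. Then $\partial_\xi(g_1 - g_2)$ vanishes to order $k-1$. This gives $k-1$ relations between the $(k-2)$-jets of $\sigma_\xi$ at the two branches.
\item At a branch $z \mapsto Az^2 + Bz^3 + \cdots$ of multiplicity two,
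\[
\sigma_\xi = \bigl(2 \det(A,\nu) z + 3 \det(B,\nu) z^2 + \cdots\bigr)\, dz.
\]
If the cusp is not ordinary, then $A$ and $B$ are parallel, and there is a relation between the two displayed coefficients. If another branch passes through the cusp, then the value of $\sigma_\xi$ on it is also linear in $\nu \in \C^2$, and there is a relation among these three numbers.
\item At a triple point in $T$, the values of $\sigma_\xi$ on the three branches are linear in $\nu$, and so satisfy a relation. At a double point on the boundary, two residues agree.
\end{enumerate}
The space $\Omega$ restricts surjectively to every effective divisor of degree at most $r-1$. For $r \ge 4$ and $\epsilon = 0$, this excludes everything but nodes in $T$.

For $r \ge 5$ and $\epsilon = 1$, there cannot be two independent conditions supported on a divisor of degree at most $4$. By (1)--(3), all branches are then smooth and pairwise transverse, with at most one exception: an ordinary cusp meeting no other branch, or a pair of simply tangent branches. On a nearby curve, a transverse pair or an ordinary cusp gives one node, and a simple tangency gives two. Only these last two nodes can be exchanged by a meridian.
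\end{proof}

\subsection{Braiding the boundary points}
For $w \in N/N_\Delta$, let $\cN_w \subset \cM_{0,r+2}$ be the space of $(p;a,b)$ such that $f_p(a) = f_p(b)$ and an arc from $a$ to $b$ has winding vector in the class $w$.

Put $a = \infty$ and $b = 0$, and write $p_i = \exp(2 \pi \sqrt{-1}\, \zeta_i)$. Integrating $df_p/f_p$ shows that the defining condition of $\cN_w$ is that $\sum \zeta_i n_i$ lies in $N$ and represents $w$. So, fixing a representative $\tilde w \in N$, the space $\cN_w$ is the image of the affine space
\[
\Bigl\{ \zeta \in \C^r \Bigm| \sum \zeta_i n_i = \tilde w \Bigr\},
\]
after removing the locus where two of the $p_i$ coincide.

\begin{lemma}\label{lemma:braids}
Suppose that $\Delta$ is not thin. Then every $\cN_w$ is smooth, irreducible, and dominates $\cM_{0,r}$. Moreover, $\pi_1(\cN_0) \to \pi_1(\cM_{0,r})$ is surjective.
\end{lemma}
\begin{proof}
The linear forms vanishing on $S = \{\sum \zeta_i n_i = 0\}$ are those of the form $\sum \pair{m,n_i} \zeta_i$. Since $\Delta$ is not thin, the forms $\zeta_i - \zeta_j$ for $i<j$ restrict to nonzero, pairwise non-proportional forms on $S$.

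It follows that $\cN_w$ is a nonempty open subset of a translated subtorus of $(\C^*)^r/\C^*$, of dimension $r-3$. Its projection to $\cM_{0,r}$ has finite fibers where $f_p$ is birational, and fibers of dimension at most one elsewhere. By Lemma \ref{lemma:meridian}, it is dominant.

A general affine line in $S$ meets the $\binom{r}{2}$ hyperplanes $\zeta_i = \zeta_j$ in distinct points. The lines in $\C^r$ with this property form a connected Zariski-open set, over which the punctured lines form a fiber bundle. So Zariski's theorem on general lines \cite{Zariski} applies to our line: the fundamental group of the punctured line surjects onto the pure braid group $PB_r$.

Choose a disk in this line containing all the punctures. As $S$ is a linear subspace, we may rescale so that the $\zeta_i$ are uniformly small on this disk. The exponential map is injective near $0$, so the $p_i$ trace the same braids as the $\zeta_i$. Since $PB_r$ surjects onto $\pi_1(\cM_{0,r})$, the result follows.
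\end{proof}

\begin{proposition}\label{prop:monodromy}
Suppose that $\Delta$ is not thin. Then every element of $N/N_\Delta$ is the winding class of a node of the general rational curve. Every permutation of the admissible nodes that fixes the remaining nodes is realized by $\pi_1(U)$.
\end{proposition}
\begin{proof}
The first claim is the dominance in Lemma \ref{lemma:braids}.

The part of $\cN_0$ over $U$ is a connected covering space, whose fiber is the set of admissible nodes with ordered branches. Its fundamental group surjects onto $\pi_1(\cN_0)$, and hence onto $\pi_1(\cM_{0,r})$. Therefore the kernel of $\pi_1(U) \to \pi_1(\cM_{0,r})$ acts transitively on the admissible nodes.

This kernel is generated by meridians. By Lemma \ref{lemma:meridian}, its image in the symmetric group on all the nodes is generated by transpositions. Such a group is the product of the symmetric groups on its orbits, and the admissible nodes form one orbit.
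\end{proof}

\section{Proofs of Theorems \ref{theorem:smooth} and \ref{theorem:lattice}}\label{section:proofs}

Here we combine degeneration with monodromy. Suppose that $r \ge 4$. By Theorem \ref{theorem:degeneration} and Lemmas \ref{lemma:branches} and \ref{lemma:meridian}, every component of $V_g$ is obtained by smoothing some $g$ nodes of a general rational curve. In particular, its general member is nodal. If $\pi_1(U)$ realizes all permutations of the nodes, then $V_g$ is irreducible. Proposition \ref{prop:monodromy} thus gives the following.

\begin{proposition}\label{prop:nonthin}
If $\Delta$ is not thin and $N_\Delta = N$, then $V_g(\Delta)$ is irreducible for all $0 \le g \le \delta$. \qed
\end{proposition}

\subsection{Smooth surfaces}

\begin{lemma}\label{lemma:thinsmooth}
If $X$ is smooth and $\Delta$ is thin, then $\delta = 0$ or $r \ge 2\delta + 4$.
\end{lemma}
\begin{proof}
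Choose coordinates on $M$ in which the vector $m$ witnessing thinness is horizontal and primitive. Then $|\pair{m,n_i}|$ is the height of the segment $m_i$. If $\Delta$ has no horizontal side, then $r \le 4$. By smoothness, $\Delta$ is then equivalent to a unit triangle or square, and $\delta = 0$.

Otherwise we may assume that the bottom side is horizontal. By smoothness, the two segments adjacent to it have height one. If $\Delta$ has height one, then $\delta = 0$. If not, thinness implies that the left and right boundaries each consist of two segments, of heights $1$ and $b$. Smoothness at the top of $\Delta$ forces $b = 1$.

So $\Delta$ has height two, and its middle row has length $\delta + 1$. At each end of this row, the two adjacent segments have determinant $0$ or $1$. The lengths of the top and bottom rows therefore sum to at least $2(\delta+1) - 2$, and $r \ge 2\delta + 4$.
\end{proof}

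\begin{proof}[Proof of Theorem \ref{theorem:smooth}]
Smoothness gives $N_\Delta = N$, and the case $\delta = 0$ is trivial. By Proposition \ref{prop:nonthin} and Lemma \ref{lemma:thinsmooth}, we may assume that $r \ge 2\delta + 4$.

Let $F \in V_0$ be nodal, and let $D$ be the divisor of the $2\delta$ preimages of its nodes. Consider the polynomials supported in $\Delta$ that are singular at every node of $F$. Modulo $F$, the Poincar\'e residue embeds them in $H^0(K_{\CP^1}(\sum p_i - D))$, which has dimension $r - 1 - 2\delta$. There are $r + \delta$ monomials in $\Delta$, so the $3\delta$ conditions for being singular at the nodes are independent.

The space of nodal rational curves with an ordering of the nodes is thus an open subset of a projective bundle over an open subset of $T^\delta$. It is irreducible, so monodromy in $V_0$ realizes every permutation of the nodes. As above, it follows that $V_g$ is irreducible.
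\end{proof}

\subsection{Polygons with long sides}
For the rest of the paper, assume that all sides of $\Delta$ have length at least $5$. Then $\Delta$ is not thin.

Let $N_\Delta \subset N' \subset N$ be a lattice of index $d$ in $N$, and let $T' \to T$ be the corresponding cover. The vectors $n_i \in N'$ determine a polygon $\Delta'$ for $T'$. It has the same side lengths as $\Delta$, and by Pick's formula it has
\[
\delta(N') = \frac{\Area(\Delta)}{d} - \frac{r}{2} + 1
\]
interior lattice points. A curve in $V_g(\Delta)$ lifts to $V_g(\Delta')$ exactly when its winding lattice lies in $N'$. Conversely, by Lemma \ref{lemma:dimension}, a general member of any component of $V_g(\Delta')$ has general boundary values, so it maps birationally onto a member of $V_g(\Delta)$.

Taking $N' = N_\Delta$, the admissible nodes of a general rational curve are the nodes of its lift. There are at least $6$ of them, since $\Delta'$ contains five times a lattice triangle.

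\begin{lemma}\label{lemma:lowgenus}
For $g = 1, 2$, a component of $V_g$ is determined by its winding lattice. Over the component of $V_1$ with winding lattice $N$, monodromy acts $2$-transitively on the nodes.
\end{lemma}
\begin{proof}
Let the sides of $\Delta$ have lengths $\ell_1, \dots, \ell_s$ and primitive normals $\nu_1, \dots, \nu_s$. Put $q = [N:N_\Delta]$, and choose a basis $m, m'$ of $M$ such that $N_\Delta = \{n \mid \pair{m',n} \in q\Z\}$.

Let $C$ be an integral nodal curve of arithmetic genus at most $3$, with generalized Jacobian $J$. Consider maps from $C$ to $X$ that have the prescribed boundary behavior and send the nodes into $T$. Up to translation, such a map is given by disjoint reduced divisors $D_k$ of degree $\ell_k$ in the smooth locus of $C$. These must satisfy
\[
\sum \pair{m,\nu_k} [D_k] = 0, \qquad \sum \frac{\pair{m',\nu_k}}{q} [D_k] = \theta
\]
for some $\theta \in J[q]$. Under the identification $J[q] \cong H^1(C;\Z/q)$, the class $\theta$ describes the cover obtained by taking a $q^{th}$ root of $\chi^{m'}$. It is thus the homomorphism $H_1(C;\Z) \to N/N_\Delta$ induced by $\psi$.

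The coefficients of these two equations define a surjection $\Z^s \to \Z^2$. For fixed $\theta$, their solutions in $\prod \Pic^{\ell_k}(C)$ therefore form a translate of $J^{s-2}$. Since $\ell_k \ge 5$, all line bundles of degree $\ell_k$ are nonspecial, and the tuples $(D_k)$ form an open subset of a product of projective bundles over this translate. The construction works in families. So a connected family of pairs $(C,\theta)$ over a smooth base gives an irreducible or empty family of maps.

For smooth $C$ of genus $g$, the $\Sp_{2g}(\Z)$-orbit of $\theta$ is determined by its image in $\Z/q$. This proves the first claim.

For the second, let $C$ be a genus one curve $E$ with two ordered pairs of points identified, and suppose that $\theta$ is surjective on $H_1(E;\Z)$. The group $\SL_2(\Z)$ acts transitively on such restrictions. Dragging one point of a pair around a loop $\gamma$ changes the value of $\theta$ on a cycle through that node by $\pm\theta(\gamma)$. It does not change the values on $H_1(E;\Z)$ or on a cycle through the other node. So all such pairs $(C,\theta)$ lie in one connected family. Hence the space of nodal genus one curves with winding lattice $N$ and an ordered pair of nodes is irreducible.
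\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:lattice}]
The intermediate lattices $N'$ correspond to the divisors $d$ of $[N:N_\Delta]$. By passing to $\Delta'$, it suffices to show that for $1 \le g \le \delta$, exactly one component of $V_g$ has winding lattice $N$. By Proposition \ref{prop:nonthin}, we may assume that $N_\Delta \ne N$.

By Proposition \ref{prop:monodromy}, a general rational curve has a node whose winding class generates $N/N_\Delta$. Smoothing it gives the unique component $V_1^N$ of $V_1$ with winding lattice $N$. The same proposition gives a loop in $V_0$ that transposes two admissible nodes and fixes the others. Pushing this loop into the branch of $V_1^N$ just described, we find a transposition in the monodromy of $V_1^N$. This monodromy is $2$-transitive by Lemma \ref{lemma:lowgenus}, so it is the full symmetric group. By Lemma \ref{lemma:branches}, exactly one component of $V_g$ contains $V_1^N$ in its closure, and its winding lattice is $N$.

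It remains to show that any component $V$ of $V_g$ with winding lattice $N$ contains $V_1^N$ in its closure. By Theorem \ref{theorem:degeneration}, the closure contains some component of $V_1$. Choose one whose winding lattice $N_1$ is maximal, and suppose that $N_1 \ne N$. Then $V$ is obtained from it by smoothing $g-1$ nodes, at least one of which enlarges $N_1$. Smoothing only that node gives a component $V'$ of $V_2$ in the closure of $V$, with winding lattice $N_2 \supsetneq N_1$.

On a general rational curve, smooth first a node whose winding class generates $N_2/N_\Delta$, and then an admissible node. The resulting genus two curve has winding lattice $N_2$, so it lies in $V'$ by Lemma \ref{lemma:lowgenus}. The closure of $V'$ therefore contains a component of $V_1$ with winding lattice $N_2$. This contradicts the maximality of $N_1$.
\end{proof}

\end{document}
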